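\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\n{\mathbf{n}}
\def\V{\mathcal{V}}
\def\A{\mathcal{A}}
\def\curl{\operatorname{curl}}

\begin{document}

\title{Global regularity and dissipation enhancement by transport noise\\ for the 3D Euler and Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Euler and Navier--Stokes equations on $\R^3$ with a transport noise acting on the vorticity. The noise is divergence free, linear in space and driven by finitely many Brownian motions, and it does not alter the enstrophy balance. We prove that smooth solutions are global with probability close to one if the intensity is large, and with positive probability for every intensity. The results are uniform in the viscosity $\nu\ge0$ and include the Euler equations. The kinetic energy decays exponentially, and the enstrophy is dissipated in a time of order $\log(1/\nu)$.
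\end{abstract}

\textbf{Keywords:} 3D Euler equations, transport noise, suppression of blow-up, dissipation enhancement

\textbf{MSC (2020):} 60H15, 60H50, 35Q31

\section{Introduction}

This paper deals with the vorticity equation on $\R^3$ driven by transport noise,
\begin{equation}\label{spde}
d\omega+(u\cdot\nabla\omega-\omega\cdot\nabla u)\,dt=\nu\Delta\omega\,dt+\Pi(\circ\, dW\cdot\nabla\omega),
\qquad u=\curl(-\Delta)^{-1}\omega .
\end{equation}
Here $\nu\ge0$, $\Pi$ is the Leray projection and $\circ$ denotes Stratonovich integration. This way of perturbing the equation is due to Flandoli and Luo \cite{FL}. We take
\begin{equation}\label{noise}
W(t,x)=\sqrt\kappa\,\sum_{j=1}^m S_jx\,B^j_t ,
\end{equation}
where the $B^j$ are independent Brownian motions and the $S_j$ are trace-free matrices which generate the Lie algebra $\mathfrak{sl}_3(\R)$. Two matrices are enough. The isotropic choice is the smooth self-similar Kraichnan field, or Batchelor flow, see \cite{CZDG}. We normalize the $S_j$ so that the intensity $\kappa$ equals the top Lyapunov exponent of the flow of $W$. The noise is invisible in the enstrophy balance:
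\begin{equation}\label{balance}
\frac{d}{dt}\|\omega\|_{L^2}^2+2\nu\|\nabla\omega\|_{L^2}^2=2\<\omega\cdot\nabla u,\omega\>.
\end{equation}
We will show that it nevertheless prevents blow-up, even when $\nu=0$.

Transport noise moves a solution to high frequencies, where diffusion acts faster. For passive scalars this is expressed by the scaling limit of Galeati \cite{Gal} and by the mixing and decay estimates in \cite{CZDG,GY,LTZ}. One of the main uses of the effect is the suppression of singularities. Flandoli and Luo \cite{FL} proved that on the torus, for fixed $\nu>0$, a strong noise concentrated on high modes makes the solutions of \eqref{spde} global with high probability. Other parabolic equations are treated in \cite{FGL}, and Navier-slip boundary conditions in \cite{Zhao}. Recently Agresti \cite{Agr} obtained such a theorem for noise which transports the velocity, and Agresti, Butori and Luongo \cite{ABL} included stretching by the noise in a logarithmically hyperdissipative model. These results on blow-up rely on the viscosity, and the noise is chosen in terms of it.

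It is natural to ask what survives when the diffusion degenerates. Dong, Luo and Tang \cite{DLT} showed that dissipation enhancement persists for the $p$-Laplace equation, whose diffusivity vanishes with the gradient. We consider the extreme case, a three-dimensional fluid with no lower bound on the viscosity. For the Euler equations, global smooth solutions have been produced by noises that act on the amplitude of the solution \cite{BMX,GHV}. Jiao and Romito \cite{JR} delay blow-up with a modified, ``pseudo-transport'' noise. Rough Kraichnan noise has a smoothing effect of its own, which was exploited in two dimensions in \cite{CM}. A smooth transport noise has no such effect, and it makes the higher Sobolev norms grow exponentially. To our knowledge, no noise of this kind was known to give global smooth solutions of the 3D Euler equations.

Let $\mathcal D$ be the set of divergence free fields $u_0\in H^\infty=\bigcap_kH^k(\R^3)$ such that
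\[
[u_0]:=\big\|\<\xi\>^8\hat\omega_0\big\|_{L^\infty}<\infty,\qquad \omega_0=\curl u_0,
\]
and put $\|u_0\|_{X^N}=\|u_0\|_{H^N}+[u_0]$. Every divergence free Schwartz field is in $\mathcal D$. For $u_0\in\mathcal D$, equation \eqref{spde} has a unique smooth mild solution on a maximal interval $[0,\tau)$. It is constructed path by path, for all $u_0$ and $\nu$ at once (Section \ref{sec:mild}). Our main result is the following.

\begin{theorem}\label{thm-global}
There is an integer $N$, depending only on $S_1,\dots,S_m$, and for each $\kappa>0$ there is a finite random variable $\Xi\ge1$, whose law does not depend on $\kappa$, such that the following holds $\P$-a.s. For all $\nu\ge0$ and all $u_0\in\mathcal D$ with $\Xi\|u_0\|_{X^N}\le\kappa$, one has $\tau=\infty$ and
\begin{equation}\label{main-est}
\|u(t)\|_{L^2}\le\Xi\, e^{-\kappa t/3}\|u_0\|_{X^N},\qquad
\|\nabla u(t)\|_{L^\infty}\le\Xi\,\|u_0\|_{X^N},\qquad t\ge0 .
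\end{equation}
In particular, for each $\varepsilon>0$ there is $C_\varepsilon$ such that, if $\kappa\ge C_\varepsilon R$, then with probability at least $1-\varepsilon$ all solutions with $\|u_0\|_{X^N}\le R$ and $\nu\ge0$ are global and smooth.
\end{theorem}

The second result identifies the time scale of enstrophy dissipation.

\begin{theorem}\label{thm-diss}
The variable $\Xi$ can be chosen so that the solutions in Theorem \ref{thm-global} also satisfy $\|\omega(t)\|_{L^2}\le2\|\omega_0\|_{L^2}$ and
\begin{equation}\label{diss-est}
\frac14\|\omega_0\|_{L^2}^2-\frac\nu\kappa\, e^{3\kappa t}\,\Xi^2\|u_0\|_{X^N}^2
\le\|\omega(t)\|_{L^2}^2\le
\frac{\Xi^2\|u_0\|_{X^N}^2}{1+\frac\nu\kappa\,(e^{2\kappa t/3}-1)},\qquad t\ge0 .
\end{equation}
\end{theorem}

Thus the dissipation time has the exact order $\kappa^{-1}\log(\kappa/\nu)$ as $\nu\to0$. For $\nu=0$ the vorticity never becomes small in $L^2$, and $\|\nabla\omega\|_{L^2}\ge\|\omega\|_{L^2}^2/\|u\|_{L^2}$ grows exponentially. The last result imposes no relation between the noise and the datum.

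\begin{theorem}\label{thm-weak}
For every $\kappa>0$ and every $u_0\in\mathcal D$ there is an event of positive probability on which, for all $\nu\ge0$, one has $\tau=\infty$ and $\sup_t e^{\kappa t/3}\|u(t)\|_{L^2}<\infty$.
\end{theorem}

We use both the linearity of $W$ in $x$ and the absence of a stretching term $\omega\cdot\nabla W$ in \eqref{spde}. The theorems do not cover periodic noise, Lie transport noise or $p$-Laplace viscosity, and they say nothing about the unperturbed equations.

Here is the idea of the proof. The noise stretches most wave vectors and aligns them with one direction $\n_t$. The vorticity then forms thin layers, the velocity decays, and the term $\omega\cdot\nabla u$ decays with it. Two difficulties remain. First, in coordinates moving with the noise, the transporting field does \emph{not} decay, because of the wave vectors near one exceptional plane. We show that the amplitudes of these modes are almost frozen and that the field they generate is almost a shear. It is therefore small in a suitable anisotropic norm. Second, the estimates lose derivatives. We recover them from the $H^N$ norm of the velocity in the moving coordinates, which grows at an exponential rate \emph{independent of $N$}.

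Moving wave vectors are classical in rapid distortion theory \cite{BP}. Trading regularity in a moving frame for decay of the velocity is the principle of inviscid damping \cite{BM}. Pairing a pointwise Fourier bound with growing energy norms is borrowed from modified scattering \cite{HN}. Global 3D Euler flows near another linear field, the rigid rotation, were constructed by dispersive methods in \cite{GPW}.

Section \ref{sec:prelim} contains commutator estimates. Section \ref{sec:noise} describes typical realizations of the noise and the moving frame. Section \ref{sec:path} is the deterministic core of the argument, and the three theorems are deduced in Section \ref{sec:proofs}. The local theory is in the appendix.

\section{Preliminaries}\label{sec:prelim}

We use the unitary Fourier transform and write $\<\xi\>=(1+|\xi|^2)^{1/2}$. The norm and inner product of $L^2(\R^3)$ are $\|\cdot\|$ and $\<\cdot,\cdot\>$; for a constant matrix, $\|\cdot\|$ is the operator norm. Put $\|g\|_{H^k}=\|\<\xi\>^k\hat g\|$ and $\|g\|_{\A^k}=\|\<\xi\>^k\hat g\|_{L^1}$. We have $\|g\|_{L^\infty}\le(2\pi)^{-3/2}\|g\|_{\A^0}$, and the inequalities of Cauchy--Schwarz and Young give
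\begin{equation}\label{product}
\begin{gathered}
\|g\|_{\A^k}\le C\|g\|_{H^{k+2}},\qquad \|gh\|_{H^k}\le C_k\|g\|_{\A^k}\|h\|_{H^k},\\
\<\xi\>^k|\widehat{gh}(\xi)|\le C_k\|g\|_{H^k}\|h\|_{H^k}.
\end{gathered}
\end{equation}

\begin{lemma}\label{calderon}
There is an absolute constant $q_0\ge2$ with the following property. Let $L\in SL_3(\R)$ with $\|L\|+\|L^{-1}\|\le\rho$, and let $\mathcal T$ be the Fourier multiplier with symbol $|\zeta|^2/|L\zeta|^2$. For $u,g\in H^\infty$ with $\nabla\cdot u=0$,
\[
|\<\mathcal Tg,u\cdot\nabla g\>|\le\rho^{q_0}\|\nabla u\|_{L^\infty}\|g\|^2 .
\]
\end{lemma}

\begin{proof}
By Calder\'on's commutator theorem \cite{Cal}, a multiplier $\mathcal T$ with a smooth $0$-homogeneous symbol $\psi$ satisfies
\[
\|[\mathcal T,a]\partial_jg\|\le C\|\psi\|_{C^k(\mathbb S^2)}\|\nabla a\|_{L^\infty}\|g\|
\]
for Lipschitz $a$, with absolute constants $C$ and $k$. In our case $\mathcal T$ is symmetric and $u\cdot\nabla$ is skew, so $2\<\mathcal Tg,u\cdot\nabla g\>=\sum_j\<[\mathcal T,u_j]\partial_jg,g\>$. The $C^k$ norm of the symbol is at most polynomial in $\rho$, and $\rho\ge2$.
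\end{proof}

Given $M\in SL_3(\R)$, write $D=M\nabla$. If $v\in H^\infty$ and $D\cdot v=0$, set $w=D\times v$ and $V=M^{\top}v$. Then
\begin{equation}\label{BS}
\hat v=\frac{iM\xi\times\hat w}{|M\xi|^2},\qquad|\hat w|=|M\xi|\,|\hat v|,\qquad v\cdot D=V\cdot\nabla,\qquad\nabla\cdot V=0 .
\end{equation}
For an invertible symmetric matrix $\Theta$ with $\|\Theta\|\le1$, define
\begin{equation}\label{defV}
\V=\int_{\R^3}|\Theta\xi|\,\<\xi\>^2\,|\Theta^{-1}\hat V(\xi)|\,d\xi .
\end{equation}
Let $J$ and $J_N$ be the multipliers with symbols $\<\Theta\xi\>^3$ and $|\Theta\xi|^N$.

\begin{lemma}\label{commutator}
For each $N\ge2$ there is $c_N\ge1$, independent of $M$ and $\Theta$, such that, with $g=J_Nv$,
\begin{align}
\|J(V\cdot\nabla w)-V\cdot\nabla Jw\|&\le c_N\V\,\|Jw\|,\label{comm1}\\
\|J_N(v\cdot Dv)-v\cdot Dg-g\cdot Dv\|&\le(c_N\V+1)\|g\|+c_N\|w\|_{H^3}^N\|v\| .\label{comm2}
\end{align}
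\end{lemma}

\begin{proof}
Let $\xi$ be the frequency of the first factor and $\zeta$ that of the second. Put $p=\Theta\xi$ and $p'=\Theta\zeta$, so that
\begin{equation}\label{pairing}
|\hat v(\xi)\cdot M\zeta|=|\hat V(\xi)\cdot\zeta|\le|\Theta^{-1}\hat V(\xi)|\,|p'| .
\end{equation}
Since $|\<p+p'\>^3-\<p'\>^3|\le C|p|\<p\>^2\<p'\>^2$, Young's convolution inequality gives \eqref{comm1}.

In \eqref{comm2} the symbol satisfies
\[
\big||p+p'|^N-|p|^N-|p'|^N\big|\le C_N\min(|p|,|p'|)\max(|p|,|p'|)^{N-1}.
\]
By \eqref{pairing}, the region $|p|\le|p'|$ contributes at most $C_N\V\|g\|$. In the other region we use $|\hat v(\xi)\cdot M\zeta|\,|\hat v(\zeta)|\le|\hat v(\xi)|\,|\hat w(\zeta)|$. Its contribution is at most
\[
C_N\|w\|_{\A^1}\|J_{N-1}v\|\le C_N'\|w\|_{H^3}\|v\|^{1/N}\|g\|^{1-1/N}\le\|g\|+C_N''\|w\|_{H^3}^N\|v\| .\qedhere
\]
\end{proof}

\section{Choice of noise $W$ and mild formulation of \eqref{spde}}\label{sec:noise}

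The substitution
\begin{equation}\label{scaling}
\omega(t)\to\kappa^{-1}\omega(t/\kappa),\qquad B_t\to\sqrt\kappa\,B_{t/\kappa},\qquad\nu\to\nu/\kappa
\end{equation}
reduces \eqref{spde} to the case $\kappa=1$, which we assume from now on.

\subsection{Choice of noise}

Define the skew-symmetric matrices
\[
\Sigma_j(\zeta)=|\zeta|^{-2}\big(S_j^\top\zeta\otimes\zeta-\zeta\otimes S_j^\top\zeta\big),\qquad\zeta\ne0,
\]
and solve
\begin{equation}\label{MR}
dM_t=\sum_jS_j^\top M_t\circ dB^j_t,\qquad dR_t(\xi)=\sum_j\Sigma_j(M_t\xi)R_t(\xi)\circ dB_t^j,
\end{equation}
with $M_0=R_0=I$. The unit vector $M_t\xi/|M_t\xi|$ solves the same linear equation as the columns of $R_t(\xi)$. Hence
\begin{equation}\label{path}
\begin{gathered}
M_t\in SL_3(\R),\qquad R_t(\xi)\in SO(3),\qquad R_t(c\xi)=R_t(\xi)\quad(c\in\R\setminus\{0\}),\\
R_t(\xi)\frac{\xi}{|\xi|}=\frac{M_t\xi}{|M_t\xi|}.
\end{gathered}
\end{equation}

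Since the $S_j^\top$ generate $\mathfrak{sl}_3(\R)$, Chow's theorem and the support theorem \cite{SV} show that the law of $M_1$ has full support in $SL_3(\R)$. By Furstenberg's theorem \cite{Fur}, the top Lyapunov exponent $\lambda_1$ of $M_t$ is positive. Replacing $B_s$ by $B_{t-s}-B_t$ shows that $M_t^{-1}$ has the law of $M_t$. Thus $\lambda_3=-\lambda_1$, and $\lambda_2=0$ because $\det M_t=1$. We multiply all the $S_j$ by one constant so that
\[
(\lambda_1,\lambda_2,\lambda_3)=(1,0,-1).
\]
This is the normalization mentioned in the introduction.

Any jointly continuous pair $(M_t,R_t(\xi))_{t\ge t_0}$ satisfying \eqref{path}, with $t_0\ge0$ an integer, will be called a \emph{path}. For a path, put
\begin{gather*}
M_{s,t}=M_tM_s^{-1},\qquad R_{s,t}(M_s\xi)=R_t(\xi)R_s(\xi)^\top,\\
\rho_n=\sup_{n\le t\le n+1}\Big(\|M_{n,t}\|+\|M_{n,t}^{-1}\|+{\rm Lip}\big(R_{n,t}|_{\mathbb S^2}\big)\Big).
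\end{gather*}
For the random path \eqref{MR}, the pair $(M_{n,t},R_{n,t})$ solves \eqref{MR} started at time $n$, so the $\rho_n$ are i.i.d. They have all moments. Indeed, the equation for $M_t$ is linear, and $(M_t\xi/|M_t\xi|,R_t(\xi))$ is given by a smooth stochastic flow on the compact manifold $\mathbb S^2\times SO(3)$, whose derivatives have all moments \cite[Section 4.6]{Kun}. We fix
\[
\eta=10^{-3},\qquad q=q_0+2,\qquad\Gamma=2\,\E\rho_0^q,\qquad G_t={\rm diag}(e^t,1,e^{-t}).
\]

\begin{definition}\label{regular}
Let $K\ge1$. A path is $(K,t_0)$-regular if there is $O\in SO(3)$ such that, for all $\xi$, all $t\ge t_0$ and all integers $n\ge t_0$,
\begin{gather}
K^{-1}e^{-\eta t}|G_tO\xi|\le|M_t\xi|\le Ke^{\eta t}|G_tO\xi|,\label{R1}\\
\rho_n\le Ke^{\eta n},\qquad\sum_{i=t_0}^n\rho_i^q\le K+\Gamma n.\label{R2}
\end{gather}
\end{definition}

\begin{lemma}\label{typical}
$\P$-a.s., the path \eqref{MR} is $(K,0)$-regular for some finite $K$.
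\end{lemma}

\begin{proof}
Condition \eqref{R2} follows from the law of large numbers. The multiplicative ergodic theorem \cite{Rue} gives a random, positively oriented orthonormal basis $(e_i)$ with $n^{-1}\log|M_ne_i|\to\lambda_i$. Let $O$ have rows $e_i$. Since $\log\rho_n=o(n)$, the matrix $M_tO^\top G_t^{-1}$ has norm $e^{o(t)}$. Its determinant is one, so the same holds for its inverse. This gives \eqref{R1}.
\end{proof}

\subsection{Mild formulation}\label{sec:mild}

Define $\mathcal S_t$ by $\widehat{\mathcal S_tf}(M_t\xi)=R_t(\xi)\hat f(\xi)$. By \eqref{path}, this operator is unitary on $L^2$ and preserves real divergence free fields. A \emph{smooth mild solution} of \eqref{spde} is a field $u\in C([0,\tau);H^\infty)$, divergence free, whose vorticity satisfies
\begin{equation}\label{mild}
\omega(t)=\mathcal S_t\omega_0+\int_0^t\mathcal S_t\mathcal S_s^{-1}F(s)\,ds,\qquad F=\nu\Delta\omega+\curl(u\times\omega).
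\end{equation}
Proposition \ref{local} provides a unique maximal solution, and it is adapted.

\begin{proposition}
Let $\phi$ be divergence free with $\hat\phi\in C_c^\infty(\R^3\setminus\{0\})$. On $[0,\tau)$ the smooth mild solution satisfies the weak form of \eqref{spde}:
\[
d\<\omega,\phi\>=\<F,\phi\>\,dt-\sum_j\<\omega,S_jx\cdot\nabla\phi\>\circ dB^j .
\]
\end{proposition}

\begin{proof}
The field $f=\mathcal S_t^{-1}\omega$ is $C^1$ in time, and
\[
\<\omega,\phi\>=\int R_t(\xi)\hat f(t,\xi)\cdot\overline{\hat\phi(M_t\xi)}\,d\xi .
\]
After stopping, $\xi$ ranges over a compact set and we may apply the chain rule under the integral. The derivative of $f$ gives $\<F,\phi\>\,dt$. The differential of $R_t$ contributes nothing, because $\Sigma_j(\zeta)$ maps $\zeta^\perp$ into the span of $\zeta$, while $\hat\phi(\zeta)\perp\zeta$. The last factor gives the stochastic term, because $S_j^\top\zeta\cdot\nabla_\zeta\hat\phi$ is the Fourier transform of $-S_jx\cdot\nabla\phi$.
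\end{proof}

We now pass to the moving coordinates $y=M_t^\top x$. Put
\[
v(t,y)=u(t,x),\qquad w(t,y)=\omega(t,x),\qquad D=M_t\nabla_y,\qquad V=M_t^\top v .
\]
This change of variables preserves all $L^r$ norms and turns $\nabla_x$ into $D$. From here on, $\nabla$ and the Sobolev norms of $v,w,V$ refer to $y$. The relations \eqref{BS} hold with $M=M_t$. Let $\mathcal R_t$ be the multiplier with symbol $R_t(\xi)$, and let $D^2=D\cdot D$. Then \eqref{mild} becomes
\begin{equation}\label{moving}
w=\mathcal R_tf,\qquad\partial_tf=\nu D^2f+\mathcal R_t^{-1}\big(D\times(v\times w)\big),\qquad\nabla\cdot f=0,
\end{equation}
where $D\times(v\times w)=w\cdot Dv-V\cdot\nabla w$. This problem makes sense for any path. Since $|\hat w|=|\hat f|$,
\begin{equation}\label{modulus}
\tfrac12\partial_t|\hat w|^2=-\nu|M_t\xi|^2|\hat w|^2+{\rm Re}\big(\overline{\hat w}\cdot(iM_t\xi\times\widehat{v\times w})\big).
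\end{equation}
Hence the rotations drop out of every energy estimate with a fixed scalar Fourier weight. Moreover, for a.e.\ $\xi$,
\begin{equation}\label{duhamel}
|\hat w(t,\xi)|\le|\hat w(t_0,\xi)|+\int_{t_0}^t|M_s\xi|\,|\widehat{v\times w}(s,\xi)|\,ds .
\end{equation}

\section{Pathwise global regularity}\label{sec:path}

This section is deterministic. The next proposition covers two situations: small data at time $0$, and large data at a time $t_0$ when the wave vectors are already well aligned.

\begin{proposition}\label{core}
Let $A_0\ge1$, $\Lambda=8A_0\Gamma+4$ and $N=\lceil240\Lambda\rceil+1$. For every $K\ge1$ there are $\delta>0$ and $C_0$, depending only on $A_0,\Gamma,K$, with the following property. Let the path be $(K,t_0)$-regular, let $\nu\ge0$, and consider a maximal smooth solution of \eqref{moving} on $[t_0,\tau)$. Suppose that, for some $A>0$,
\begin{gather}
\big\|\<\xi\>^N|\xi|^{-1}\hat w(t_0)\big\|\le A,\qquad\big\|\<\xi\>^8\hat w(t_0)\big\|_{L^\infty}\le\min(A,A_0),\label{data}\\
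A(1+A)^Ne^{-t_0/100}\le\delta .\label{small}
\end{gather}
Then $\tau=\infty$ and, for $t\ge t_0$,
\begin{gather}
\|v\|_{H^8}\le C_0Ae^{-t/3},\qquad\|w\|_{H^8}\le C_0Ae^{t/30},\qquad\|Dv\|_{L^\infty}\le C_0A,\label{core1}\\
\Big|\frac d{dt}\|w\|^2+2\nu\|Dw\|^2\Big|\le\beta(t)\|w\|^2,\qquad\text{where }\beta\ge0,\ \int_{t_0}^\infty\beta\,dt\le1 .\label{core2}
\end{gather}
\end{proposition}

We first fix notation. Let $e_1,e_2,e_3$ be the rows of the matrix $O$ in \eqref{R1}. For a vector $z$, write $z^i=z\cdot e_i$ and $z'=z-z^1e_1$. In \eqref{defV} and Lemma \ref{commutator} we take
\[
\Theta\xi=\xi^1e_1+\theta\xi',\qquad\theta=(22A_0Nc_N)^{-1}.
\]
The proof is a continuity argument. Let $b\ge1$ and $\alpha=bA$, and assume that on some interval $[t_0,T]\subset[t_0,\tau)$,
\begin{equation}\label{boot}
\|v(t)\|_{H^8}\le\alpha e^{-t/3},\qquad\|w(t)\|_{H^8}\le\alpha e^{t/30}.
\end{equation}
All the lemmas below concern $t\in[t_0,T]$. The constants $C$, and those hidden in $\lesssim$, depend only on $A_0,\Gamma,K$. They do not depend on $b,A,t_0,T$ or $\nu$. We will choose $b$ first and $\delta$ afterwards. By \eqref{small} we may therefore assume, for each of the finitely many constants $C$ that occur, that
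\begin{equation}\label{absorb}
C(\alpha+\alpha^2)e^{-t_0/100}\le\theta,\qquad C\alpha^2e^{-t_0/100}\le A,\qquad A^Ne^{-t_0/100}\le1 .
\end{equation}

The normal to the layers is $\n_t=M_te_1/|M_te_1|$.

\begin{lemma}\label{geometry}
For $t_0\le s\le t$,
\begin{gather}
|\n_t\times M_t\xi|\lesssim e^{\eta t}|\xi|,\qquad
|M_s\xi|\lesssim e^{\eta s}|\xi|+e^{(1+\eta)s-(1-\eta)t}|M_t\xi|,\label{g1}\\
\int\frac{\<\xi\>^{-4}}{|M_t\xi|}\,d\xi\lesssim e^{-(1-2\eta)t},\qquad
\int\frac{\<\xi\>^{-4}}{|M_t\xi|^2}\,d\xi\lesssim e^{-(1-5\eta)t},\label{g2}\\
\int_{|M_t\xi|\le e^{t/2}}\<\xi\>^{-4}d\xi\lesssim e^{-(1/2-\eta)t}.\label{g3}
\end{gather}
Moreover, for each $\xi'\ne0$,
\begin{equation}\label{g4}
\int_\R\frac{|M_te_1\times M_t\xi|}{|M_t\xi|^2}\,d\xi^1=\pi .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{R1}, $|M_t\xi'|\lesssim e^{\eta t}|\xi|$, $|M_te_1|\lesssim e^{(1+\eta)t}$ and $|\xi^1|\lesssim e^{-(1-\eta)t}|M_t\xi|$. These bounds give \eqref{g1} and \eqref{g3}. For \eqref{g2}, combine \eqref{R1} with
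\[
|G_tO\xi|\ge|e^t\xi^1|^{1-\eta}|\xi^2|^\eta,\qquad
|G_tO\xi|^2\ge|e^t\xi^1|^{1-\eta}|\xi^2|^{1-\eta}|e^{-t}\xi^3|^{2\eta};
\]
the resulting singularities are integrable. The integral in \eqref{g4} is the angle swept by $\xi^1M_te_1+M_t\xi'$ as it runs along a line that misses the origin.
\end{proof}

Alignment makes the vortex stretching as small as the velocity.

\begin{lemma}\label{stretch}
For $0\le j\le3$, one has $\|w\cdot Dv\|_{H^j}\lesssim\alpha e^{-0.3t}\|w\|_{H^j}$. Consequently \eqref{core2} holds on $[t_0,T]$, and $\|w(t)\|\le2\|w(t_0)\|\le2A$.
\end{lemma}

\begin{proof}
Since $\hat w(\zeta)=iM_t\zeta\times\hat v(\zeta)$, we have $|\n_t\cdot\hat w(\zeta)|\le|\n_t\times M_t\zeta|\,|\hat v(\zeta)|$. Split $M_t\xi$ into its components orthogonal and parallel to $\n_t$. By \eqref{BS} and \eqref{g1},
\begin{align*}
|\hat w(\zeta)\cdot M_t\xi|\,|\hat v(\xi)|
&\le|\hat w(\zeta)|\,|\n_t\times M_t\xi|\,|\hat v(\xi)|+|\n_t\cdot\hat w(\zeta)|\,|\hat w(\xi)|\\
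&\lesssim e^{\eta t}\big(|\hat w(\zeta)|\,|\xi|\,|\hat v(\xi)|+|\zeta|\,|\hat v(\zeta)|\,|\hat w(\xi)|\big).
\end{align*}
Thus $\|w\cdot Dv\|_{H^j}\lesssim e^{\eta t}\|v\|_{\A^4}\|w\|_{H^j}$, and \eqref{boot} gives the first assertion. Integrating \eqref{modulus} in $\xi$ and using $\nabla\cdot V=0$ yields \eqref{core2} with $\beta=C\alpha e^{-0.3t}$. Its integral is at most one by \eqref{absorb}.
\end{proof}

The next lemma shows that the modes which are not stretched keep a bounded amplitude.

\begin{lemma}\label{pointwise}
For a.e.\ $\xi$,
\begin{equation}\label{pw}
\<\xi\>^8|\hat w(t,\xi)|\le\min(A,A_0)+C\alpha^2\big(e^{-t_0/4}|\xi|+e^{-t/4}|M_t\xi|\big).
\end{equation}
Moreover, $\|v(t)\|\lesssim Ae^{-0.45t}$.
\end{lemma}

\begin{proof}
By \eqref{product} and \eqref{boot}, $\<\xi\>^8|\widehat{v\times w}(s,\xi)|\lesssim\alpha^2e^{-0.3s}$. Inserting this and the second bound of \eqref{g1} into \eqref{duhamel} gives \eqref{pw}.

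On the set $\{|M_t\xi|>e^{t/2}\}$, the $L^2$ norm of $\hat v$ is at most $e^{-t/2}\|w\|\le2Ae^{-t/2}$. On its complement we use \eqref{pw} and \eqref{absorb} in the form
\[
|\hat v(t,\xi)|\lesssim A\<\xi\>^{-7}|M_t\xi|^{-1}+\alpha^2e^{-t/4}\<\xi\>^{-8}.
\]
By \eqref{g2}, \eqref{g3} and \eqref{absorb}, the $L^2$ norm there is bounded by a constant times
\[
Ae^{-(1-5\eta)t/2}+\alpha^2e^{-(1-\eta)t/2}\lesssim Ae^{-0.45t}.\qedhere
\]
\end{proof}

We turn to the transporting field, which is bounded but need not decay.

\begin{lemma}\label{transport}
One has
\[
\|V\|_{\A^3}\le22A_0,\qquad c_N\V\le1/N,\qquad\|w\|_{H^3}\lesssim Ae^{t/N}.
\]
\end{lemma}

\begin{proof}
Recall that $V^i=v\cdot M_te_i$. By \eqref{R1} and \eqref{boot},
\begin{equation}\label{Vprime}
\|V'\|_{\A^3}\lesssim e^{\eta t}\|v\|_{H^5}\lesssim\alpha e^{-0.3t}.
\end{equation}
For the first component, \eqref{BS}, \eqref{pw} and \eqref{absorb} give
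\[
\<\xi\>^3|\hat V^1|\le\frac{|M_te_1\times M_t\xi|}{|M_t\xi|^2}
\Big(2A_0\<\xi'\>^{-4}+C\alpha^2e^{-t/4}|M_t\xi|\<\xi\>^{-5}\Big).
\]
By \eqref{g4}, the first term has integral exactly $2\pi^2A_0$. Since $|M_te_1\times M_t\xi|\lesssim e^{(1+2\eta)t}|\xi|$, the bound \eqref{g2} shows that the second has integral at most $C\alpha^2e^{(4\eta-1/4)t}\le1$. Hence $\|V^1\|_{\A^3}\le21A_0$, and the first assertion follows.

As $V$ is divergence free, $|\xi^1|\,|\hat V^1|\le|\xi|\,|\hat V'|$. Therefore
\[
|\Theta\xi|\,|\Theta^{-1}\hat V|\le\theta|\xi|\,|\hat V^1|+2\theta^{-1}|\xi|\,|\hat V'| .
\]
With \eqref{Vprime} and \eqref{absorb}, this yields $\V\le22\theta A_0=(Nc_N)^{-1}$.

Finally, multiply \eqref{modulus} by $\<\Theta\xi\>^6$ and integrate. The norms $\|Jw\|$ and $\|w\|_{H^3}$ are equivalent. By \eqref{comm1} and Lemma \ref{stretch},
\[
\frac d{dt}\|Jw\|\le\Big(\frac1N+C\alpha e^{-0.3t}\Big)\|Jw\| .
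\]
Gr\"onwall's inequality and \eqref{absorb} give the last assertion.
\end{proof}

The highest-order estimate needs a bound on $Dv$ with no growth at all. The operators $\mathcal R_t$ are singular integrals, but on aligned modes their increments are close to constant rotations. This allows us to use the maximum principle.

\begin{lemma}\label{sup}
One has
\[
\|Dv(t)\|_{L^\infty}\le\min(A,A_0)+C(\alpha+\alpha^2)e^{-t_0/4}\le2A_0 .
\]
\end{lemma}

\begin{proof}
Let $n\ge t_0$ be an integer and $t\in[n,n+1]$. The operator $\mathcal Q=\mathcal R_n\mathcal R_t^{-1}$ has symbol $R_{n,t}(M_n\xi)^\top$. Write $\mathcal Q=Q+\mathcal E$, where $Q=R_{n,t}(\n_n)^\top$ is a rotation independent of $\xi$. Since $R_{n,t}$ is even and Lipschitz on $\mathbb S^2$, the symbol of $\mathcal E$ is bounded by
\[
C\rho_n\frac{|\n_n\times M_n\xi|}{|M_n\xi|}\lesssim e^{2\eta n}\frac{|\xi|}{|M_n\xi|}.
\]
By Cauchy--Schwarz and \eqref{g2}, for any $h\in H^3$,
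\begin{equation}\label{Eest}
\|\mathcal Eh\|_{L^\infty}\lesssim e^{-0.45n}\|h\|_{H^3}.
\end{equation}

The real field $\varphi=\mathcal Qw=\mathcal R_nf$ equals $w$ at time $n$. By \eqref{moving},
\[
\partial_t\varphi+V\cdot\nabla\varphi-\nu D^2\varphi
=\mathcal Q(w\cdot Dv)+V\cdot\nabla\mathcal Ew-\mathcal E(V\cdot\nabla w).
\]
By \eqref{Eest} and Lemmas \ref{stretch} and \ref{transport}, the $L^\infty$ norm of the right-hand side is at most
\[
C\|w\cdot Dv\|_{H^2}+Ce^{-0.45n}\|V\|_{\A^3}\|w\|_{H^4}\lesssim(\alpha+\alpha^2)e^{-n/4}.
\]
Apply the maximum principle to $z\cdot\varphi$ for each unit vector $z$. Since $Qw=\varphi-\mathcal Ew$, we obtain
\[
\|w(t)\|_{L^\infty}\le\|w(n)\|_{L^\infty}+C(\alpha+\alpha^2)e^{-n/4}.
\]
We sum over $n$ and note that $\|w(t_0)\|_{L^\infty}\le\min(A,A_0)$ by \eqref{data}. This proves the stated bound with $w$ in place of $Dv$.

To conclude, write $\widehat{Dv}=-\zeta\otimes(\zeta\times\hat w)$ with $\zeta=M_t\xi/|M_t\xi|$. This expression is even in $\zeta$. Replacing $\zeta$ by $\n_t$ therefore changes it by at most $C|\n_t\times\zeta|\,|\hat w|\lesssim e^{\eta t}|\xi|\,|\hat v|$. Hence $\|Dv\|_{L^\infty}\le\|w\|_{L^\infty}+C\alpha e^{-0.3t}$.
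\end{proof}

In the last lemma it is essential that $\Lambda$ does not depend on $N$.

\begin{lemma}\label{top}
One has $\|v(t)\|_{H^N}+\|w(t)\|_{H^{N-1}}\lesssim Ae^{\Lambda t}$.
\end{lemma}

\begin{proof}
Let $g=J_Nv$. The factor $|M_t\xi|^{-1}$ in $|\hat g|$ is not differentiable in time, so we freeze it on each interval $[n,n+1]$ and set
\[
Y_n(t)^2=\int|\Theta\xi|^{2N}\frac{|\hat w(t,\xi)|^2}{|M_n\xi|^2}\,d\xi=\<\mathcal Tg,g\> .
\]
Here $\mathcal T$ has symbol $|M_t\xi|^2/|M_n\xi|^2$. In the $x$ variable it is the operator of Lemma \ref{calderon} with $L=M_{n,t}^{-1}$. We have
\begin{equation}\label{freeze}
\|\mathcal Tg\|\le\rho_n^2\|g\|,\qquad\|g(t)\|\le\rho_nY_n(t),\qquad Y_n(n)=\|g(n)\| .
\end{equation}
The field $\mathcal Tg$ is $D$-divergence free, and $v\times w+v\cdot Dv$ is a $D$-gradient. Thus \eqref{modulus} gives
\[
Y_nY_n'\le-\<\mathcal Tg,J_N(v\cdot Dv)\>=-\<\mathcal Tg,\;v\cdot Dg+g\cdot Dv+r\>,
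\]
where $r$ is the remainder in \eqref{comm2}. By Lemmas \ref{pointwise} and \ref{transport} and by \eqref{absorb},
\[
\|r\|\le2\|g\|+CA^{N+1}e^te^{-0.45t}\le2\|g\|+C_2Ae^t
\]
for some $C_2\lesssim1$. Lemmas \ref{calderon} and \ref{sup}, together with \eqref{freeze}, now yield
\[
Y_n'\le6A_0\rho_n^q\,(Y_n+C_2Ae^t).
\]
So $Y_n+C_2Ae^t$ grows by at most the factor $\exp(7A_0\rho_n^q)$ on $[n,n+1]$. Using \eqref{freeze} again,
\[
\|g(t)\|+C_2Ae^t\le\exp(8A_0\rho_n^q)\big(\|g(n)\|+C_2Ae^n\big),\qquad t\in[n,n+1].
\]
By \eqref{R1} and \eqref{data}, $\|g(t_0)\|\lesssim Ae^{2t_0}$. Iterating and applying \eqref{R2}, we get $\|g(t)\|\lesssim Ae^{(8A_0\Gamma+2)t}$. The lemma follows from $\|v\|_{H^N}\lesssim\|v\|+\|g\|$ and $\|w\|_{H^{N-1}}\le\|M_t\|\,\|v\|_{H^N}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Interpolate between Lemma \ref{top} and the $L^2$ bounds of Lemmas \ref{stretch} and \ref{pointwise}. Since $N-1\ge240\Lambda$, we find
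\begin{equation}\label{improved}
\begin{aligned}
\|v\|_{H^8}&\le C_1Ae^{-0.45t+8(\Lambda+1)t/N}\le C_1Ae^{-t/3},\\
\|w\|_{H^8}&\le C_1Ae^{8\Lambda t/(N-1)}\le C_1Ae^{t/30},
\end{aligned}
\end{equation}
with $C_1\ge1$ independent of $b$. At $t=t_0$, the bounds that we interpolated follow from \eqref{data}, \eqref{R1} and \eqref{g2} alone. So \eqref{improved} holds at $t_0$ without assuming \eqref{boot}.

Take $b=2C_1$, and then $\delta$ so small that \eqref{absorb} holds. By continuity, \eqref{boot} holds on all of $[t_0,\tau)$. Lemma \ref{sup} and Proposition \ref{local} give $\tau=\infty$. The estimates \eqref{core1} and \eqref{core2} follow from \eqref{improved}, \eqref{absorb} and Lemmas \ref{stretch} and \ref{sup}.
\end{proof}

\section{Suppression of blow-up and dissipation enhancement}\label{sec:proofs}

By \eqref{scaling}, it suffices to prove the three theorems for $\kappa=1$. The same substitution shows that the law of $\Xi$ does not depend on $\kappa$.

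\begin{proof}[Proof of Theorem \ref{thm-global}]
Take $A_0=1$ in Proposition \ref{core}; this fixes $N$. Let $K$ be the least integer for which the path \eqref{MR} is $(K,0)$-regular. It is measurable because $SO(3)$ is compact, and it is finite a.s.\ by Lemma \ref{typical}. With $\delta$ and $C_0$ corresponding to this $K$, set
\[
\Xi=\max\{1,\ 2^N/\delta,\ 2KC_0\}.
\]
If $0<A:=\|u_0\|_{X^N}\le1/\Xi$, then \eqref{data} and \eqref{small} hold with $t_0=0$. Hence $\tau=\infty$, and \eqref{main-est} follows from \eqref{core1}. For the last assertion, choose $C_\varepsilon$ with $\P(\Xi>C_\varepsilon)\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-diss}]
Let $z=\|w\|^2=\|\omega\|^2$ and $A=\|u_0\|_{X^N}$. By \eqref{core2}, $z(t)\le4z(s)$ for $s\le t$. For the upper bound in \eqref{diss-est} we may therefore assume that $z>0$ on $[0,t]$. Since $z\le\|v\|\,\|Dw\|$,
\[
\Big(\frac1z\Big)'\ge-\frac\beta z+\frac{2\nu}{\|v\|^2}\ge-\frac\beta z+\frac{2\nu e^{2t/3}}{C_0^2A^2}.
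\]
As $z(0)\le C_0^2A^2$, integration gives $1/z(t)\ge\big(1+3\nu(e^{2t/3}-1)\big)/(4C_0^2A^2)$.

For the lower bound, \eqref{R1} and \eqref{core1} give $\|Dw\|\le KC_0Ae^{3t/2}$. By \eqref{core2},
\[
z(t)\ge\frac14z(0)-2\nu\int_0^t\|Dw\|^2ds\ge\frac14z(0)-\nu K^2C_0^2A^2e^{3t}.\qedhere
\]
\end{proof}

To treat weak noise, we let it align the wave vectors during a time so short that the nonlinearity has almost no effect.

\begin{proof}[Proof of Theorem \ref{thm-weak}]
\emph{Step 1: parameters.} Let $A_0=1+[u_0]$, and let $N$ be given by Proposition \ref{core}. Let $E^N=H^N\cap\dot H^{-1}$. Choose $A\ge A_0$ so large that
\[
\|f\|_{E^N}\le2\|\omega_0\|_{E^N}\quad\Longrightarrow\quad\big\|\<\xi\>^N|\xi|^{-1}\hat f\big\|\le A .
\]
By Lemma \ref{typical}, there is a deterministic $K_0$ such that the path \eqref{MR} is $(K_0,0)$-regular with positive probability. Choose an integer $t_0$ such that \eqref{small} holds with the $\delta$ that corresponds to $K=2K_0$.

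By Gram--Schmidt, there is an open neighbourhood $\mathcal U$ of $I$ in $SL_3(\R)$ in which each $Z$ factors as $Z=UO$. Here $O\in SO(3)$, and $U$ is lower triangular and within Hilbert--Schmidt distance $1/2$ of $I$. For $s\ge0$, conjugation by $G_s$ does not increase the entries of $U-I$ in absolute value. Hence
\begin{equation}\label{triangular}
\tfrac12|G_sO\xi|\le|G_sZ\xi|\le2|G_sO\xi|,\qquad s\ge0 .
\end{equation}

\emph{Step 2: the initial interval.} Let $\tilde O\in SO(3)$. By Chow's theorem, the control system associated with the first equation of \eqref{MR} has a trajectory from $I$ to the open set $\tilde O^\top G_{t_0}\mathcal U$. By compactness, finitely many trajectories serve for all $\tilde O$. The system has no drift, so each of them can be traversed in any time $h>0$. The support theorem thus gives a constant $L$ such that, for every $h>0$ and every $\tilde O$,
\begin{equation}\label{kick}
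\P\Big(\sup_{s\le h}\|M_s\|\le L,\ \ \tilde OM_h\in G_{t_0}\mathcal U\Big)>0 .
\end{equation}

Suppose that $\sup_{s\le h}\|M_s\|\le L$. If $h$ is small, Proposition \ref{local} gives $\tau>h$ and $\|f\|_{E^N}\le2\|\omega_0\|_{E^N}$ on $[0,h]$, for all $\nu\ge0$. Then \eqref{duhamel} and \eqref{product} with $k=9$ yield
\[
\<\xi\>^8|\hat w(h,\xi)|\le[u_0]+C(L,u_0)h .
\]
Fix a deterministic $h$ so small that the right-hand side is at most $A_0$. Then $w(h)$ satisfies the bounds \eqref{data}.

\emph{Step 3: later times.} The path $(M_{h,h+t},R_{h,h+t})_{t\ge0}$ has the law of \eqref{MR} and is independent of $B|_{[0,h]}$. With positive probability it is $(K_0,0)$-regular, with some rotation $\tilde O$. Given such a realization, the event in \eqref{kick} has positive probability. On that event $\tilde OM_h=G_{t_0}Z$ with $Z\in\mathcal U$, and so
\[
K_0^{-1}e^{-\eta t}|G_{t_0+t}Z\xi|\le|M_{h+t}\xi|\le K_0e^{\eta t}|G_{t_0+t}Z\xi|,\qquad t\ge0 .
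\]
Relabel the time $h+t$ as $t_0+t$. By \eqref{triangular}, the relabelled path satisfies \eqref{R1} with $K=2K_0$. It inherits \eqref{R2} from the increments after time $h$.

By Fubini's theorem, with positive probability $\sup_{s\le h}\|M_s\|\le L$ and the relabelled path is $(2K_0,t_0)$-regular. On this event, Proposition \ref{core} applies for every $\nu\ge0$ and gives both assertions.
\end{proof}

\appendix

\section{Local smooth solutions}

Let $E^n=H^n\cap\dot H^{-1}$, with $\|f\|_{E^n}^2=\|f\|_{H^n}^2+\||\xi|^{-1}\hat f\|^2$. In the setting of Section \ref{sec:mild}, $f\in\bigcap_nE^n$ if and only if $u\in H^\infty$.

\begin{proposition}\label{local}
Fix a path on $[t_0,\infty)$, a viscosity $\nu\ge0$ and a real divergence free field $f_0\in\bigcap_nE^n$.
\begin{itemize}
\item[\rm(i)] Problem \eqref{moving} has a unique maximal solution $f\in\bigcap_nC^1([t_0,\tau);E^n)$ with $f(t_0)=f_0$. It depends measurably on the path, and $f(t)$ depends only on the path up to time $t$.
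\item[\rm(ii)] If $\tau<\infty$, then $\sup_{t<\tau}\|Dv\|_{L^\infty}=\infty$.
\item[\rm(iii)] Let $n\ge3$ and $L\ge1$. There is $h_0>0$, depending only on $n$, $L$ and $\|f_0\|_{E^n}$, such that if $h\le h_0$ and $\|M_t\|\le L$ on $[t_0,t_0+h]$, then $\tau>t_0+h$ and $\|f\|_{E^n}\le2\|f_0\|_{E^n}$ on this interval.
\end{itemize}
\end{proposition}

\begin{proof}
We use the energy method of \cite[Chapter 3]{MB}. The operators $\mathcal R_t$ are unitary on each $E^n$, are strongly continuous in $t$, and commute with scalar multipliers. They map divergence free fields onto $D$-divergence free fields.

Let $P_k$ be the Fourier projection on $\{|\xi|\le k\}$. Apply $P_k$ to the datum and to the nonlinearity of \eqref{moving}. This gives a locally Lipschitz ODE on the divergence free part of $P_kE^0$, with solution $f_k$. On an interval where $\|M_t\|\le L$, we have $\|M_t^{-1}\|\le L^2$, and hence $\|v\|_{H^{n+1}}+\|V\|_{H^{n+1}}\le C_L\|f\|_{E^n}$. The Gagliardo--Nirenberg product inequalities and $\nabla\cdot V=0$ give
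\begin{gather*}
|\<w\cdot Dv-V\cdot\nabla w,w\>_{H^n}|\le C_{n,L}\|Dv\|_{L^\infty}\|w\|_{H^n}^2,\\
\|D\times(v\times w)\|_{\dot H^{-1}}\le L\|v\|\,\|w\|_{L^\infty}.
\end{gather*}
By unitarity of $\mathcal R_t$ and the sign of the viscous term, both the approximations and exact solutions satisfy
\begin{equation}\label{tame}
\frac d{dt}\|f\|_{E^n}\le C_{n,L}\|Dv\|_{L^\infty}\|f\|_{E^n},\qquad\|Dv\|_{L^\infty}\le C\|f\|_{H^2}.
\end{equation}
So the $f_k$ are bounded in every $E^n$ on an interval that does not depend on $k$, $n$ or $\nu$.

In the equation for a difference, the only term that loses a derivative is the transport of the difference of the vorticities. It vanishes in the $L^2$ estimate and is harmless in $\dot H^{-1}$. Thus, for $l\ge k$,
\[
\frac d{dt}\|f_l-f_k\|_{E^0}\le C\|f_l-f_k\|_{E^0}+Ck^{-1},
\]
where $C$ depends on $L$ and on the $E^3$ bounds. The sequence converges in $C_tE^0$, and by interpolation in every $C_tE^n$. The limit solves \eqref{moving}, and the same estimate without the last term gives uniqueness. The construction is measurable and non-anticipating, which proves (i). Assertions (ii) and (iii) follow from \eqref{tame}.
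\end{proof}

\end{document}
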